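\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\setlist[enumerate]{label=(\alph*),leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cl}[1]{\overline{\{#1\}}}
\newcommand{\kl}{/\!\!/}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
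\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[A Hilbert Basis Theorem for 2-Rings]{A Hilbert Basis Theorem for Rational Rigid 2-Rings of Moderate Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a rational rigid 2-ring with noetherian Balmer spectrum obeys Hilbert's basis theorem exactly when it has moderate growth: the spectra of its finitely presented commutative algebras are all noetherian if and only if each of its objects is killed by a Schur functor. We also show that, in moderate growth, stratification ascends along every finitely presented map, and that such maps satisfy Chevalley's constructibility theorem. Consequently, any finitely presented rigid 2-ring of moderate growth over a field of characteristic zero has a noetherian spectrum, whose subsets classify its localizing tensor ideals, and it satisfies the telescope conjecture. The homotopy ring of the unit is not assumed to be noetherian.
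\end{abstract}

\subjclass[2020]{18G80; 18F99, 55P43, 55U35}
\keywords{tensor triangular geometry, stratification, Schur-finiteness, Hilbert basis theorem}
\maketitle
\tableofcontents

\section{Introduction}

Barthel, Hyslop and Ramzi \cite[Theorem~A]{BHR} disproved the nerves of steel conjecture with a 2-ring that has a very short presentation, namely the free rigid 2-ring on a pointed object. Thus in higher Zariski geometry, unlike in commutative algebra, having finitely many generators and relations guarantees little. Hyslop \cite{Hys} then proved the conjecture for rational rigid 2-rings of moderate growth. These are the \emph{Schur-finite} ones, in which every object is killed by some Schur functor, and he showed that all of their primes come from fields.

This describes the points of the spectrum. To classify thick ideals one also needs its topology, and to classify localizing ideals one needs the points to generate the category. We show here that in moderate growth both behave under finitely presented maps as they do in algebraic geometry. For the topology, this behavior characterizes moderate growth.

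\subsection{Earlier work}
A finitely generated algebra over a commutative ring with noetherian spectrum again has noetherian spectrum, by Ohm and Pendleton \cite{OP}. The localizing ideals of the derived category of a noetherian ring correspond to the subsets of its spectrum, by Neeman \cite{Nee}. A category with such a classification is called \emph{stratified} \cite{BHS}.

The closest results for rational $\E_\infty$-rings assume a noetherian homotopy ring. Under that hypothesis Mathew \cite[Theorem~1.4]{Mat17} classified thick subcategories. Shamir \cite{Sha} stratified the rational cochains on spaces with noetherian cohomology and finite-dimensional homotopy, and further cases appear in \cite{DS,SW}. This hypothesis can be destroyed by attaching a single cell (Example~\ref{exa:space}). For general categories there is a theory of descent for stratification \cite{BHSZ}, a fiberwise criterion \cite{Gom}, and ascent along certain Galois extensions \cite{Bar}. To apply descent one needs a cover by categories that are already understood. Our main task is to produce such a cover from nothing but a finite presentation.

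\subsection{Results and layout}
Call a map $\cB\to\cC$ of rigid 2-rings \emph{finitely presented} if $\cC$ is a compact object among rigid 2-rings under $\cB$. For example, $\cC$ may be obtained by adjoining finitely many objects, morphisms and nullhomotopies. The main theorem is the following.

\begin{theorem}[Theorem~\ref{thm:hilbert}; Proposition~\ref{prop:converse}]\label{thm:A}
Let $\cB\to\cC$ be a finitely presented map of Schur-finite rational rigid 2-rings. If $\Spc(\cB)$ is noetherian, then so is $\Spc(\cC)$.

Moreover, a rational rigid 2-ring $\cB$ with noetherian spectrum is Schur-finite if and only if $\Spc(\Perf_{\cB}(A))$ is noetherian for every compact $A\in\CAlg(\Ind(\cB))$.
\end{theorem}

In \S2 we collect what we need about residue fields and finite presentations. In \S3 we prove that the algebra which trivializes an object is descendable on each locus of constant rank, and we use this to cover finitely presented 2-rings by finitely many smooth varieties. From these covers, \S4 derives two results that need no noetherian hypothesis.

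\begin{theorem}[Theorems~\ref{thm:strat} and~\ref{thm:chevalley}]\label{thm:B}
Let $\cB\to\cC$ be a finitely presented map of Schur-finite rational rigid 2-rings.
\begin{enumerate}
\item If $\cB$ is stratified, then so is $\cC$.
\item The map $\Spc(\cC)\to\Spc(\cB)$ sends constructible sets to constructible sets.
\end{enumerate}
\end{theorem}

In \S5 we prove a substitute for generic flatness and deduce the first half of Theorem~\ref{thm:A}. Over a field, the two theorems give:

\begin{corollary}[Corollary~\ref{cor:field}]
Let $\cC$ be a Schur-finite rigid 2-ring, finitely presented over a field of characteristic zero. Then $\Spc(\cC)$ is noetherian, its subsets classify the localizing $\otimes$-ideals of $\Ind(\cC)$, and every smashing ideal of $\Ind(\cC)$ is compactly generated.
\end{corollary}

Appendix~A shows what fails without moderate growth, which completes the proof of Theorem~\ref{thm:A}.

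\subsection{Conventions and notation}
We use the language of \cite{HA}.
\begin{enumerate}
\item From now on, a \emph{2-ring} is an essentially small, idempotent complete, stably symmetric monoidal $\infty$-category which is rigid and rational. It is \emph{generated} by a set of objects if it is their closure under tensor products, duals, shifts, cofibers and summands. A map $f$ of 2-rings extends to Ind-categories, where it has a right adjoint $f_*$.
\item An \emph{algebra} in $\cC$ is an object $A$ of $\CAlg(\Ind(\cC))$, and $\cC_A=\Perf_{\cC}(A)$. For $f\colon\cC\to\cD$ we have $\cD\otimes_{\cC}\cC_A\simeq\cD_{f(A)}$. If the image of $f$ generates $\cD$, then $\cD\simeq\cC_{f_*\one}$ \cite[Proposition~5.29]{MNN}.
\item We write $\langle M\rangle$ and $\Loc(M)$ for the thick and the localizing $\otimes$-ideal of $\Ind(\cC)$ generated by $M$.
\item The Balmer spectrum $\Spc(\cC)$ \cite{Bal05} is a spectral space whose closed constructible subsets are the supports of objects. Its constructible topology is compact Hausdorff. A \emph{stratum} is a subset $\supp(K)\cap U$ with $U$ a quasi-compact open. We write $\one_U$ for the idempotent algebra with $\Spc(\cC_{\one_U})=U$.
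\item We write $\cS_\lambda$ for Schur functors, $(b)^a$ for the partition with $a$ rows of length $b$, and $\one^{p|q}$ for $\one^{\oplus p}\oplus\Sigma\one^{\oplus q}$.
\item \emph{Periodic} means that there is a unit $u$ in $\pi_2(\one)$. An \emph{even periodic field} is a rational $\E_\infty$-ring $L$ with $\pi_*L=k[u^{\pm1}]$ for a field $k$.
\end{enumerate}

\section{Background on Points and Presentations}

\subsection{Recollection on residue fields}
A \emph{residue functor} of $\cC$ is a map $F\colon\cC\to\Perf(L)$ with $L$ an even periodic field. Put $\kappa_F=F_*L$, so that $\Perf(L)\simeq\cC_{\kappa_F}$. For $M\in\Ind(\cC)$, the projection formula
\begin{equation}\label{eq:proj}
\kappa_F\otimes M\simeq F_*F(M)
\end{equation}
shows that $\kappa_F\otimes M$ is a sum of shifts of $\kappa_F$, and that it vanishes only if $F(M)$ does. We take the following from Hyslop.

\begin{fact}[{\cite[Proposition~2.23, Theorem~3.7, Corollary~4.10]{Hys}}]\label{fact:hys}
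\leavevmode
\begin{enumerate}
\item In a nonzero 2-ring, $\cS_\lambda(\one^{p|q})=0$ if and only if the diagram of $\lambda$ contains the box $(p+1,q+1)$.
\item A 2-ring generated by Schur-finite objects is Schur-finite.
\item Every prime of a Schur-finite 2-ring is the kernel of a residue functor.
\end{enumerate}
\end{fact}

Part (c) also uses that every prime comes from a homological prime \cite{Bal20}. By (b), Schur-finiteness is inherited by the categories $\cC_A$ and by pushouts.

Let $\cC$ be Schur-finite. If $F(X)\simeq L^{p|q}$, we say that $X$ has \emph{rank} $(p|q)$ at $F$. By (a), $F$ kills $\cS_{(b+1)^{a+1}}(X)$ exactly when $p\le a$ and $q\le b$. So the rank depends only on the prime $\ker F$, and the locus where $p\le a$ and $q\le b$ is a quasi-compact open. The locus $Z_{p|q}(X)$ of rank $(p|q)$ is therefore a stratum. By quasi-compactness, only finitely many of these strata are nonempty.

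The next lemma is a form of the nerves of steel theorem \cite[Theorem~4.12]{Hys}. We include a direct argument.

\begin{lemma}\label{lem:steel}
For residue functors $F,F'$ of a Schur-finite 2-ring, $\kappa_F\otimes\kappa_{F'}\ne0$ if and only if $\ker F=\ker F'$.
\end{lemma}
\begin{proof}
If $F(X)=0\ne F'(X)$, then $\kappa_F\otimes X\otimes\kappa_{F'}$ is zero and has a shift of $\kappa_F\otimes\kappa_{F'}$ as a summand.

Conversely, suppose that $\kappa_F\otimes\kappa_{F'}=0$. By compactness, the unit of $\kappa_F$ factors through some $g\colon\one\to X$ with $X$ compact and $\one\to X\otimes\kappa_{F'}$ null. By adjunction $F'(g)=0$, whereas $F(g)$ is split by $F(X)\to F(\kappa_F)\to L$. Hence $\cofib(g)$ has different ranks at $F$ and $F'$, and the kernels differ.
\end{proof}

\begin{corollary}\label{cor:fiber}
For maps $\cC\leftarrow\cB\to\cD$ of Schur-finite 2-rings, the map
\[
\Spc(\cC\otimes_{\cB}\cD)\to\Spc(\cC)\times_{\Spc(\cB)}\Spc(\cD)
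\]
is surjective.
\end{corollary}
\begin{proof}
Represent a point of the target by residue functors of $\cC$ and $\cD$. Their restrictions $F,F'$ to $\cB$ have the same kernel. So $\Perf(L)\otimes_{\cB}\Perf(L')\simeq\cB_{\kappa_F\otimes\kappa_{F'}}$ is nonzero, and any of its primes gives a preimage.
\end{proof}

\begin{definition}
A Schur-finite 2-ring $\cC$ is \emph{stratified} if $\cL\mapsto\{\ker F: F(\cL)\ne0\}$ is a bijection from localizing $\otimes$-ideals of $\Ind(\cC)$ to subsets of $\Spc(\cC)$.
\end{definition}

We will often pass between $\cC$ and $\cC_A$ as follows. Suppose that an $A$-module lies in the thick, or localizing, ideal of $\Ind(\cC_A)$ generated by some $A$-algebras $A_i$. Then it is built from $A_i$-modules $N$, each of which is a retract of $A_i\otimes N$. So its underlying object lies in the corresponding ideal of $\Ind(\cC)$ generated by the $A_i$.

\begin{lemma}[cf.\ {\cite[Theorems~C and~D]{BHSZ}}]\label{lem:strat}
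Let $\cC$ be Schur-finite.
\begin{enumerate}
\item $\cC$ is stratified if and only if $\one\in\Loc(\kappa_F: F\text{ a residue functor})$.
\item If $\one\in\Loc(A_i: i\in I)$ for algebras $A_i$ with every $\cC_{A_i}$ stratified, then $\cC$ is stratified.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:proj} and Lemma~\ref{lem:steel}, the ideal $\Loc(\kappa_F)$ depends only on $\ker F$ and is sent to $\{\ker F\}$. So the assignment is surjective, and if it is injective then the $\kappa_F$ generate $\one$. If they generate $\one$, then any $\cL$ is generated by the objects $\kappa_F\otimes M$ with $M\in\cL$, hence by those $\kappa_F$ with $F(\cL)\neq0$. This proves (a). For (b), apply (a) and note that the algebras $\kappa_F$ of $\cC_{A_i}$ are also of this form in $\cC$.
\end{proof}

If $\Spc(\cC)$ is weakly noetherian, then $\kappa_F$ has Balmer--Favi support $\{\ker F\}$ by \eqref{eq:proj}. In that case the proof above shows that our definition agrees with that of \cite{BHS}.

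\begin{fact}[{\cite[Theorems~1.1 and~1.3]{DS}}]\label{fact:regular}
Let $R$ be an even periodic rational $\E_\infty$-ring with $\pi_0R$ regular noetherian. Then $\Spc(\Perf(R))\cong\Spec(\pi_0R)$ naturally, and $\Perf(R)$ is stratified.
\end{fact}

\subsection{Recollection on finite presentation}
The $\infty$-category of 2-rings is compactly generated. Indeed, it is cocomplete, and the underlying space of objects is a conservative functor which preserves filtered colimits and is corepresented by the free 2-ring on an object (see \cite{BHR}). As in any such category, finitely presented maps are closed under composition and base change, and a map between compact objects is finitely presented.

\begin{lemma}\label{lem:fp}
\leavevmode
\begin{enumerate}
\item An algebra $A$ in $\cC$ is compact if and only if $\cC\to\cC_A$ is finitely presented.
\item The algebras $\one_U$, and $\Sym(X)$ for $X\in\cC$, are compact.
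\item If $\cB\to\cC$ is finitely presented, then $\cC$ is generated by the image of $\cB$ and finitely many further objects.
\end{enumerate}
\end{lemma}
\begin{proof}
The functor $A\mapsto\cC_A$ is fully faithful, and its right adjoint $f\mapsto f_*\one$ preserves filtered colimits. This gives (a). Let $U$ be the complement of $\supp(K)$. An algebra $R$ receives a map from $\one_U$, necessarily unique, exactly when $\one\to K\otimes K^\vee\otimes R$ is null. This condition is compatible with filtered colimits, and the case of $\Sym(X)$ is clear. For (c), factor the identity of $\cC$ through one of the full subcategories so generated.
\end{proof}

We say that a 2-ring is \emph{of finite type} if it is Schur-finite and finitely presented over $\Perf(\Q)$.

\begin{lemma}\label{lem:approx}
Let $\cB\to\cC$ be a finitely presented map of Schur-finite 2-rings. There are maps $\cB\leftarrow\cB_0\to\cC_0$, with $\cB_0$ and $\cC_0$ of finite type, such that $\cC$ is a retract of $\cB\otimes_{\cB_0}\cC_0$ under $\cB$.
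\end{lemma}
\begin{proof}
Write $\cB\to\cC$ as a filtered colimit of maps $\cB_i\to\cC_i$ between compact 2-rings. Then $\cC=\colim\cB\otimes_{\cB_i}\cC_i$, so some $\cB\otimes_{\cB_i}\cC_i\to\cC$ has a section under $\cB$. Choose finitely many generators of $\cB_i$ and of $\cC_i$. For each, choose a Schur functor killing its image in $\cB$, respectively in $\cC$. Let $\cB_0$ be the localization of $\cB_i$ which kills the first set of Schur powers, and $\cC_0$ the localization of $\cC_i$ which kills both sets. These are of finite type by Fact~\ref{fact:hys}(b) and Lemma~\ref{lem:fp}, and $\cB\otimes_{\cB_i}\cC_i\to\cC$ factors through $\cB\otimes_{\cB_0}\cC_0$.
\end{proof}

\section{Frames and Covers}

In this section $\cC$ is Schur-finite.

\subsection{A digression on descendability}
We need a version of Mathew's descendability \cite{Mat16} relative to a stratum.

\begin{definition}
An algebra $A$ is \emph{descendable on} the stratum $Z=\supp(K)\cap U$ if $K\otimes\one_U\in\langle A\rangle$.
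\end{definition}

This passes to any smaller stratum $Z'=\supp(K')\cap U'$, and in particular it depends only on $Z$. To see this, let $\supp(N)$ be the complement of $U$. Over $U'$, the object $K'$ lies in the ideal generated by $K$ and is killed by $N$. Therefore
\[
K'\otimes\one_{U'}\simeq K'\otimes\one_{U'}\otimes\one_U\in\langle K\otimes\one_U\rangle .
\]
The notion is also stable under base change. If $A$ is descendable on $Z$ and $\ker F\in Z$, then $F(A)\ne0$, so $\ker F$ lies in the image of $\Spc(\cC_A)$.

We now recall Deligne's splitting algebra \cite{Del02}, in the form given in \cite[Theorem~4.3]{Hys}. For $X\in\cC$, the coevaluation defines an element $\delta$ of $\Sym(X\oplus X^\vee)$. Put
\[
D(X)=\Sym(X\oplus X^\vee)[\delta^{-1}].
\]
The universal maps $\one\to X\to\one$ compose to $\delta$, so $X\simeq\one\oplus X'$ over $D(X)$. The unit of $D(X)$ lies in a direct summand
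\begin{equation}\label{eq:D0}
D_0=\colim_k\ \Sym^k(X)\otimes\Sym^k(X)^\vee ,
\end{equation}
and $\one\to D_0$ is the colimit of the coevaluations of the objects $\Sym^k(X)$. Deligne and Hyslop use this to see that $D(X)$ is nonzero. We need a stronger statement.

\begin{lemma}\label{lem:uniform}
Let $X,K\in\cC$, and let $t=\dim(X)\in\pi_0(\one)$. If $t+j$ acts invertibly on $K$ for every integer $j\ge1$, then $K\otimes X\in\langle D(X)\rangle$.
\end{lemma}
\begin{proof}
Let $e_k$ be the symmetrizer on $X^{\otimes k}$. Write it as $\frac1k(e_{k-1}\otimes\mathrm{id})\bigl(1+\sum_{i<k}(i\,k)\bigr)$. Its partial trace over the last factor is then $\frac{t+k-1}{k}e_{k-1}$, as in the usual computation of $\dim\Sym^k(X)$. The partial trace over the last $k-1$ factors is thus
\[
\frac{(t+1)\cdots(t+k-1)}{k!}\,\mathrm{id}_X ,
\]
and this endomorphism factors through $\Sym^k(X)\otimes(X^\vee)^{\otimes(k-1)}$. So for every $k$, the object $M=K\otimes X$ is a retract of a tensor multiple of $\Sym^k(X)$.

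Let $\iota_k\colon I_k\to\one$ be the fiber of the coevaluation of $\Sym^k(X)$. The triangle identity gives $\Sym^k(X)\otimes\iota_k=0$, hence $M\otimes\iota_k=0$. Let $\iota\colon I\to\one$ be the colimit of the $\iota_k$, which is the fiber of $\one\to D_0$. Consider
\[
M\otimes I\otimes I\xrightarrow{\,M\otimes\iota\otimes I\,}M\otimes I\xrightarrow{\,M\otimes\iota\,}M .
\]
We use a standard argument about phantom maps. The first map vanishes on each $M\otimes I_k\otimes I_k$. By the telescope cofiber sequence, it factors through the sum of compact objects $\bigoplus_k\Sigma M\otimes I_k\otimes I_k$. The second map kills every map from a compact object. So the composite is null, and $M$ is a retract of $M\otimes\cofib(\iota^{\otimes2})$. The latter is an extension of $M\otimes D_0$ by $M\otimes I\otimes D_0$.
\end{proof}

\subsection{Frames and torsors}
Over $\Sym(\one^{p|q}\otimes X^\vee)$ there is a universal map $\one^{p|q}\to X$. Let $\Fr_{p|q}(X)$ be the localization which kills its cofiber. This \emph{frame algebra} corepresents equivalences $\one^{p|q}\simeq X$, and it is compact by Lemma~\ref{lem:fp}.

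\begin{proposition}\label{prop:frames}
If $\cC$ is periodic, then $\Fr_{p|q}(X)$ is descendable on $Z_{p|q}(X)$.
\end{proposition}
\begin{proof}
After localizing, it is enough to show that $K\in\langle\Fr_{p|q}(X)\rangle$ whenever $\supp(K)\subseteq Z_{p|q}(X)$. We induct on $p+q$, for all $\cC$ at once. If $p=q=0$, then $K\otimes X=0$, and so $K\simeq K\otimes\Fr_{0|0}(X)$.

Otherwise we may assume that $p\ge q$ and $p\geq1$, since periodicity gives $\Fr_{q|p}(\Sigma X)\simeq\Fr_{p|q}(X)$. Every residue functor with kernel in $\supp(K)$ sends $t=\dim(X)$ to $p-q\ge0$. Hence $K\otimes\cofib(t+j)$ has empty support for $j\ge1$, and Lemma~\ref{lem:uniform} applies. As $\supp(K)=\supp(K\otimes X)$, we obtain $K\in\langle D(X)\rangle$.

Over $D(X)$ we have $X\simeq\one\oplus X'$, where $X'$ has rank $(p-1|q)$ on the support of $K$. By induction, $K\otimes D(X)\in\langle\Fr_{p-1|q}(X')\rangle$. Now $\Fr_{p-1|q}(X')$ is an algebra over $\Fr_{p|q}(X)$, so
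\[
K\in\langle K\otimes K\rangle\subseteq\langle K\otimes D(X)\rangle\subseteq\langle\Fr_{p|q}(X)\rangle .\qedhere
\]
\end{proof}

\begin{definition}\label{def:torsor}
A compact algebra $A$ is a \emph{torsor over} a stratum $Z$ if it is descendable on $Z$, the image of $\Spc(\cC_A)$ lies in $Z$, and there is an equivalence of $A$-algebras
\[
A\otimes A\simeq A\otimes\mathcal O(G)\otimes\Lambda .
\]
Here $G$ is a smooth affine $\Q$-scheme in which $G(\Q)$ is Zariski dense, and $\Lambda$ is an exterior algebra over $\Q$ on finitely many generators of odd degree.
\end{definition}

Torsors are stable under base change. These are the ones we use.

\begin{example}\label{exa:torsors}
\leavevmode
\begin{enumerate}
\item The algebra $\one[u^{\pm1}]$, with $|u|=2$, has $\one$ as a summand. It is a torsor over $\Spc(\cC)$, with $G=\mathbb G_m$.
\item For $f\in\pi_0(\one)$, the algebra $\one/f=\one\otimes_{\Q[f]}\Q$ has underlying object $\cofib(f)$. It is a torsor over the support of this object, with $G$ a point and one exterior generator. The algebra $\one[f^{-1}]$ is a torsor over the open complement.
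\item For $y\in\pi_{-1}(\one)$, put $\one\kl y=\one\otimes_{\Lambda[y]}\Q$. Then $\one$ is an extension of $\one\kl y$ by $\Sigma^{-1}\one\kl y$, and $\Q\otimes_{\Lambda[y]}\Q=\Q[x]$ with $|x|=0$. So $\one\kl y$ is a torsor over $\Spc(\cC)$, with $G=\mathbb G_a$. For $y=0$ it is the polynomial algebra $\one[x]$.
\item If $\cC$ is periodic, then $A=\Fr_{p|q}(X)$ is a torsor over $Z_{p|q}(X)$, with $G=GL_p\times GL_q$. Indeed, it is descendable by Proposition~\ref{prop:frames}, and $A\otimes A\simeq A\otimes\Fr_{p|q}(\Q^{p|q})$. The last factor is $\mathcal O(G)\otimes\Lambda$, because a supermatrix is invertible exactly when its two even blocks are.
\item Let $R\to R'$ be a map of even periodic rational $\E_\infty$-rings which is finite \'etale and Galois on $\pi_0$, with group $G$. Then $R'$ is a torsor over the spectrum of $\Perf(R)$. It has $R$ as a summand, and it is compact since maps out of an \'etale algebra are computed on $\pi_0$ \cite[Corollary~7.5.4.6]{HA}.
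\end{enumerate}
\end{example}

\subsection{Covers by smooth rings}

\begin{definition}
The \emph{elementary covers} of $\cC$ are the families
\[
\{\one[u^{\pm1}]\},\qquad\{\one/f,\ \one[f^{-1}]\},\qquad\{\one\kl y\},
\]
the family $\{\Fr_{p|q}(X):Z_{p|q}(X)\ne\varnothing\}$ when $\cC$ is periodic, and the family $\{A\}$ for any compact algebra with an algebra map $A\to\one$.

A \emph{cover} is a family obtained from $\{\one\}$ by finitely many moves. Each move replaces a member $A$ by an elementary cover of $\cC_A$, or discards a member which is zero.
\end{definition}

Covers are finite families of compact algebras, and they are stable under base change.

\begin{lemma}\label{lem:covers}
If $\{A_i\}$ is a cover of $\cC$, then $\one\in\Loc(A_i:i)$, and the maps $\Spc(\cC_{A_i})\to\Spc(\cC)$ are jointly surjective.
\end{lemma}
\begin{proof}
The first claim implies the second, since then no residue functor kills every $A_i$. It suffices to prove the first for elementary covers, where only frames need an argument. List the nonempty strata $Z_{p|q}(X)$ as $Z_1,\dots,Z_n$, with $p+q$ nondecreasing. Then $U_i=Z_1\cup\dots\cup Z_i$ is a quasi-compact open. If $\supp(K)$ is the complement of $U_{i-1}$, the fiber of $\one_{U_i}\to\one_{U_{i-1}}$ lies in $\Loc(K\otimes\one_{U_i})$. By Proposition~\ref{prop:frames}, this ideal is contained in the one generated by the frame algebra of $Z_i$. Since $\one_{U_0}=0$ and $\one_{U_n}=\one$, we are done.
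\end{proof}

Let $L$ be an even periodic field. We call an $L$-algebra $R$ \emph{smooth} if it is even and $\pi_0R$ is a smooth $\pi_0L$-algebra. The next proof kills nilpotent and odd classes one at a time, as in \cite{Mat17}. The point is that for a finite presentation finitely many steps suffice.

\begin{theorem}\label{thm:cover}
Let $\cC$ be Schur-finite and finitely presented over $\Perf(L)$. Then $\cC$ has a cover $\{A_i\}$ with $\cC_{A_i}\simeq\Perf(R_i)$ for smooth $L$-algebras $R_i$.
\end{theorem}
\begin{proof}
Call $\cC$ \emph{good} if the conclusion holds, and call a ring $R$ good if $\Perf(R)$ is. A 2-ring with a cover by good ones is good.

\emph{Step 1: if $R$ is smooth and $f_1,\dots,f_m\in\pi_0R$, then the iterated quotient $R/(f)=R/(f_1,\dots,f_m)$ is good.} We use noetherian induction on $V(f)\subseteq\Spec(\pi_0R)$. If $V(f)$ is empty, the ring is zero. Otherwise, by generic smoothness, there is a $g\in\pi_0R$ such that $V(f)\smallsetminus V(g)$ is nonempty, and its reduced structure is smooth and cut out by a regular sequence $h=(h_1,\dots,h_c)$ in $\pi_0R[g^{-1}]$.

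Cover $R/(f)$ by $R/(f,g)$ and $R[g^{-1}]/(f)$. The first is good by induction. In the second, each $h_j$ is nilpotent, so it is covered by the single algebra $R[g^{-1}]/(f,h)$. The ring $S=R[g^{-1}]/(h)$ is smooth and the $f_i$ vanish in it. Therefore
\[
R[g^{-1}]/(f,h)\simeq S\otimes\Lambda[y_1,\dots,y_m],
\]
where periodicity lets us take $|y_i|=-1$. Applying $\kl y_1,\dots,\kl y_m$ covers this ring by $S$.

\emph{Step 2: finite cell $L$-algebras are good.} We induct on the number of cells. By periodicity, attaching a cell to $R$ gives $R/f$ or $R\kl y$, where $f$ or $y$ may be zero. If $R$ is covered by smooth rings $R_i$, then the new ring is covered by the $R_i/f$ or by the $R_i\kl y$. The former are good by Step 1. The latter are the smooth rings $R_i[x]$, since $y=0$ in the even ring $R_i$.

\emph{Step 3: compact $L$-algebras are good.} Such an algebra $R$ is a retract of a finite cell algebra $R'$. Then $R'$ is a compact augmented $R$-algebra, so $\{R'\}$ is an elementary cover.

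\emph{Step 4: the general case.} By Lemma~\ref{lem:fp}(c), $\cC$ is generated by finitely many objects. Taking the cover by frames for each of them in turn reduces us to the case where $\cC$ is generated by its unit. Then $\cC\simeq\Perf(R)$, and $R$ is a compact $L$-algebra by Lemma~\ref{lem:fp}(a).
\end{proof}

\begin{corollary}\label{cor:absolute}
A 2-ring of finite type has a cover by smooth $\Q[u^{\pm1}]$-algebras. Its spectrum is noetherian, and so is that of any $\cC$ as in Theorem~\ref{thm:cover}.
\end{corollary}
\begin{proof}
For the first claim, begin with the cover $\{\one[u^{\pm1}]\}$. In both cases the spectrum is a finite union of continuous images of noetherian spaces, by Fact~\ref{fact:regular} and Lemma~\ref{lem:covers}.
\end{proof}

\section{Stratification and Constructibility}

\begin{theorem}\label{thm:strat}
Let $f\colon\cB\to\cC$ be a finitely presented map of Schur-finite 2-rings. If $\cB$ is stratified, then so is $\cC$.
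\end{theorem}
\begin{proof}
Let $F\colon\cB\to\Perf(L)$ be a residue functor. Then $\cC_{f(\kappa_F)}\simeq\cC\otimes_{\cB}\Perf(L)$ is Schur-finite and finitely presented over $\Perf(L)$. By Theorem~\ref{thm:cover} it has a cover by smooth rings. So it is stratified, by Fact~\ref{fact:regular} and Lemmas~\ref{lem:covers} and~\ref{lem:strat}(b). Since the $\kappa_F$ generate $\Ind(\cB)$ as a localizing ideal, the $f(\kappa_F)$ generate $\Ind(\cC)$. Now apply Lemma~\ref{lem:strat}(b) once more.
\end{proof}

Before turning to Chevalley's theorem, we record a reduction which we will use twice.

\begin{lemma}\label{lem:images}
Let $\cB\to\cC$ be a finitely presented map of Schur-finite 2-rings. Every constructible $W\subseteq\Spc(\cC)$ is a finite union of images of continuous maps
\[
\Spc(\cB\otimes_{\cB_0}\cC_0)\to\Spc(\cC)
\]
over $\Spc(\cB)$, with $\cB_0$ and $\cC_0$ of finite type.
\end{lemma}
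\begin{proof}
We may assume that $W$ is a stratum $\supp(K)\cap U$. Let $A$ run through the algebras $\Fr_{p|q}(K)$ formed over $\one_U[u^{\pm1}]$, with $(p,q)\ne(0,0)$. Only finitely many are nonzero, and by Example~\ref{exa:torsors} the images of the spaces $\Spc(\cC_A)$ have union $W$. Apply Lemma~\ref{lem:approx} to each $\cB\to\cC_A$. A map with a retraction is surjective on spectra.
\end{proof}

\begin{theorem}\label{thm:chevalley}
For a finitely presented map $\cB\to\cC$ of Schur-finite 2-rings, the image in $\Spc(\cB)$ of a constructible subset of $\Spc(\cC)$ is constructible.
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:fiber}, taking images commutes with base change. By Lemma~\ref{lem:images}, we may therefore assume that $\cB$ and $\cC$ are of finite type and consider the image $E$ of the whole spectrum.

Cover $\cB$ by smooth $\Q[u^{\pm1}]$-algebras $R_i$, and cover each $\cC\otimes_{\cB}\Perf(R_i)$ by smooth $\Q[u^{\pm1}]$-algebras $R_{ij}$. The preimage of $E$ in $\Spec(\pi_0R_i)$ is the union of the images of the varieties $\Spec(\pi_0R_{ij})$. It is constructible by the classical theorem of Chevalley. For the constructible topologies, $\coprod_i\Spec(\pi_0R_i)\to\Spc(\cB)$ is a continuous surjection of compact Hausdorff spaces, hence a quotient map. So $E$ is open and closed in the constructible topology.
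\end{proof}

\section{The Basis Theorem}

Corollary~\ref{cor:absolute} will show that a finitely presented map has noetherian fibers. To deduce that its source is noetherian, we must compare the fiber over a prime with the fibers over its specializations. For schemes this is done by generic flatness. Here we prove its topological consequence, generic openness, directly. All 2-rings in this section are Schur-finite.

\subsection{Torsors are open}
The following lemma is close to Sanders' results on the quotient maps induced by faithful functors \cite{San}.

\begin{lemma}\label{lem:submersive}
Let $A$ be descendable on a stratum $Z$, and write $\phi\colon\Spc(\cC_A)\to\Spc(\cC)$. If $E\subseteq Z$ is constructible and $\phi^{-1}(E)$ is closed in $\phi^{-1}(Z)$, then $E$ is closed in $Z$.
\end{lemma}
\begin{proof}
Suppose not. As $E$ is constructible, some $P_0\in E$ has a specialization in $Z\smallsetminus E$. Choose a maximally generic point $Q$ of $\cl{P_0}\cap Z\smallsetminus E$. Then choose a maximally special point $P$ among the generizations of $Q$ in $\cl{P_0}\cap E$. Both exist because these sets are pro-constructible, hence spectral. By construction, no prime lies strictly between $P$ and $Q$.

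Pick $N\in\cC$ whose support contains $Q$ but not $P$. The set $\{P,Q\}$ is the filtered intersection of the strata $Z'\subseteq Z$ containing it, and on this set $E$ agrees with the complement of $\supp(N)$. By compactness they agree on some such $Z'$. Replacing $Z$ by $Z'$ and localizing, we may assume that
\[
Z=\supp(K)\quad\text{and}\quad E=Z\smallsetminus\supp(N).
\]

The support of $K\otimes A\in\cC_A$ is now the disjoint union of the closed sets $\phi^{-1}(E)$ and $\phi^{-1}(Z\cap\supp(N))$. In a rigid idempotent complete category, such a decomposition comes from a direct sum decomposition \cite[Theorem~2.11]{Bal07}. So $K\otimes A\simeq M_1\oplus M_2$, with $N\otimes M_1=0$ and $M_2\in\langle N\rangle$.

Since $N$ is dualizable, there are no nonzero maps in either direction between objects killed by $N$ and objects of $\langle N\rangle$. The objects of $\Ind(\cC)$ which decompose in this way therefore form a thick $\otimes$-ideal. It contains $K\otimes A$, hence $K\otimes K$, hence $K$. In the resulting decomposition $K\simeq K_1\oplus K_2$ we have $\supp(K_1)=E$. So $E$ is closed, which contradicts $P\in E$ and $Q\notin E$.
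\end{proof}

\begin{definition}
Let $\cB\to\cC$ be a map, let $W\subseteq\Spc(\cC)$, and let $Z\subseteq\Spc(\cB)$ contain the image of $W$. For $\cB\to\cD$, write $W_{\cD}\subseteq\Spc(\cC\otimes_{\cB}\cD)$ and $Z_{\cD}\subseteq\Spc(\cD)$ for their preimages. We say that $W\to Z$ is \emph{universally open} if $W_{\cD}\to Z_{\cD}$ is open for every Schur-finite $\cD$.
\end{definition}

This property is stable under composition, under passing to an open subset of $W$, and under restricting to the preimage of any subset of $Z$.

\begin{proposition}\label{prop:open}
If $A$ is a torsor over $Z$, then $\phi\colon\Spc(\cC_A)\to Z$ is surjective and universally open.
\end{proposition}
\begin{proof}
Surjectivity was noted in \S3.1. Torsors are stable under base change, so it is enough to prove openness. Each $g\in G(\Q)$, together with the augmentation of $\Lambda$, gives an $A$-algebra map $A\otimes A\to A$. Its restriction to the second factor is an endomorphism of $A$. This induces a continuous self-map $\gamma_g$ of $\Spc(\cC_A)$ over $Z$. For a quasi-compact open $U\subseteq\Spc(\cC_A)$, we claim that
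\[
\phi^{-1}\phi(U)=\bigcup_{g\in G(\Q)}\gamma_g^{-1}(U).
\]
The inclusion $\supseteq$ is clear. For the other, let $x\colon\cC_A\to\Perf(L)$ be a residue functor whose restriction $F$ to $\cC$ has kernel in $\phi(U)$. Then
\[
F(A)\simeq x(A\otimes A)\simeq L\otimes\mathcal O(G)\otimes\Lambda .
\]
By Corollary~\ref{cor:fiber}, $U$ has nonempty preimage in $\Spc(\Perf(F(A)))$. The augmentation of $\Lambda$ is descendable, so $U$ also has nonempty preimage in
\[
\Spc(\Perf(L\otimes\mathcal O(G)))=G_{\pi_0L}.
\]
This open set contains some $g\in G(\Q)$, which says that $\gamma_g(\ker x)\in U$. The claim follows.

Thus $\phi(U)$ has open preimage, and it is constructible by Theorem~\ref{thm:chevalley}. Apply Lemma~\ref{lem:submersive} to $Z\smallsetminus\phi(U)$.
\end{proof}

\subsection{Generic openness}

\begin{definition}
Let $\cB\to\cC$ be a map of 2-rings of finite type, and let $P'\in\Spc(\cC)$ lie over $P\in\Spc(\cB)$. The map is \emph{open at $P'$} if $U\to\cl P$ is universally open for some nonempty open subset $U$ of $\cl{P'}$.
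\end{definition}

\begin{lemma}\label{lem:openat}
Let $\cB\to\cC\to\cD$ be maps of 2-rings of finite type, and let $P''\mapsto P'\mapsto P$ be a prime of $\cD$ and its images.
\begin{enumerate}
\item If the two maps are open at $P'$ and $P''$, then the composite is open at $P''$.
\item If the composite is open at $P''$, then $\cB\to\cC$ is open at $P'$.
\end{enumerate}
Moreover, let $Q$ be any prime of $\cB$.
\begin{enumerate}[resume]
\item If $A$ is a torsor over a stratum containing $Q$, then $\cB\to\cB_A$ is open at some prime over $Q$.
\item Every cover of $\cB$ has a member $A$ such that $\cB\to\cB_A$ is open at some prime over $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
All the spectra involved are noetherian, by Corollary~\ref{cor:absolute}. For (a), shrink the open subset of $\cl{P''}$ so that it maps into the open subset of $\cl{P'}$.

For (b), let $U''\subseteq\cl{P''}$ be as in the definition. Its image in $\cl{P'}$ contains $P'$ and is constructible by Theorem~\ref{thm:chevalley}. So it contains a nonempty open $U'$. Shrink $U''$ to the preimage of $U'$. By Corollary~\ref{cor:fiber}, $U''\to U'$ stays surjective after any base change. Since $U''\to\cl P$ is universally open, so is $U'\to\cl P$.

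For (c), let $Y$ be the preimage of $\cl Q$, which is nonempty. A stratum containing $Q$ meets $\cl Q$ in an open subset. So $Y\to\cl Q$ is universally open by Proposition~\ref{prop:open}. Take an irreducible component of $Y$ and remove the others. What remains has open image, so its generic point lies over $Q$ and has the required property.

By (a), it suffices to prove (d) for elementary covers. An augmented algebra is handled by applying (b) to $\cB\to\cB_A\to\cB$. Every other elementary cover consists of torsors over strata which cover the spectrum, so (c) applies.
\end{proof}

\begin{lemma}\label{lem:chart}
Let $P$ be a prime of a 2-ring $\cB$ of finite type. There is a map $\cB\to\Perf(R)$, with $R$ smooth over $\Q[u^{\pm1}]$ and $\pi_0R$ a domain, such that the generic point of $\Spec(\pi_0R)$ lies over $P$ and the map is open there.
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:absolute} and Lemma~\ref{lem:openat}(d), there is a map $\cB\to\Perf(S)$, with $S$ smooth, which is open at some $\mathfrak p\in\Spec(\pi_0S)$ over $P$. Choose $g\notin\mathfrak p$ such that $\mathfrak p[g^{-1}]$ is generated by a regular sequence $h$ and has smooth quotient. Put $R=S[g^{-1}]/(h)$. The map $S\to R$ is a composite of torsors as in Example~\ref{exa:torsors}(b), and the generic point is the only prime over $\mathfrak p$. Conclude by Lemma~\ref{lem:openat}(c) and (a).
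\end{proof}

\begin{theorem}\label{thm:generic}
A map $\cB\to\cC$ of 2-rings of finite type is open at every prime.
\end{theorem}
\begin{proof}
Let $P'\mapsto P$, and choose $\cB\to\Perf(R)$ for $P$ as in Lemma~\ref{lem:chart}. By Corollary~\ref{cor:fiber}, $\cC\otimes_{\cB}\Perf(R)$ has a prime lying over $P'$ and over the generic point of $T=\pi_0R$. Apply Lemma~\ref{lem:chart} to this prime to obtain a smooth ring $R'$. Then $T\to T'=\pi_0R'$ is an injection of finitely generated domains over $\Q$.

Choose a transcendence basis $x=(x_1,\dots,x_n)$ of $T'$ over $T$. It defines a map $R[x]\to R'$. Let $E$ be a Galois closure of the fraction field of $T'$ over that of $T[x]$. For a suitable nonzero $g\in T[x]$, the integral closure $T''$ of $T[x][g^{-1}]$ in $E$ is finite \'etale and Galois over $T[x][g^{-1}]$, contains $T'$, and is \'etale over $T'$. By \cite[Theorem~7.5.0.6]{HA}, $T'\to T''$ lifts to an \'etale map $R'\to R''$.

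The composite $R\to R''$ factors as
\[
R\to R[x]\to R[x][g^{-1}]\to R''.
\]
By Example~\ref{exa:torsors}(c), (b) and (e), this is a composite of torsors over open sets. So it is universally open by Proposition~\ref{prop:open}. By Lemma~\ref{lem:openat}(a), $\cB\to\Perf(R'')$ is open at the generic point. This map factors through $\cC$, and the generic point lies over $P'$. Lemma~\ref{lem:openat}(b) finishes the proof.
\end{proof}

Since openness was proved universally, it can be pulled back to an arbitrary base.

\begin{corollary}\label{cor:dense}
Let $\cB\to\cC$ be a finitely presented map of Schur-finite 2-rings, inducing $\phi$ on spectra. Let $W\subseteq\Spc(\cC)$ be constructible and let $P\in\Spc(\cB)$. There is a nonempty open $V\subseteq\cl P$ such that
\[
W\cap\phi^{-1}(V)\subseteq\overline{W\cap\phi^{-1}(P)} .
\]
\end{corollary}
\begin{proof}
The property passes to finite unions and to continuous images over $\Spc(\cB)$. By Lemma~\ref{lem:images}, we may assume that $\cC=\cB\otimes_{\cB_0}\cC_0$ and $W=\Spc(\cC)$. By Theorem~\ref{thm:generic} and noetherian induction, $\Spc(\cC_0)$ is a finite union of subsets, each of which is universally open over a closed subset of $\Spc(\cB_0)$. Pulling back gives $W=W_1\cup\dots\cup W_n$, with open maps $W_i\to Z_i$ to closed subsets of $\Spc(\cB)$.

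Let $V$ be the complement in $\cl P$ of those $Z_i$ which do not contain $P$. For each of the other indices, $W_i\cap\phi^{-1}(\cl P)\to\cl P$ is open. Hence every nonempty open subset of its source meets $\phi^{-1}(P)$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:hilbert}
Let $\cB\to\cC$ be a finitely presented map of Schur-finite 2-rings. If $\Spc(\cB)$ is noetherian, then so is $\Spc(\cC)$.
\end{theorem}
\begin{proof}
Write $\phi$ for the map on spectra. By Corollary~\ref{cor:fiber}, each fiber of $\phi$ is a continuous image of some $\Spc(\cC\otimes_{\cB}\Perf(L))$. So the fibers are noetherian, by Corollary~\ref{cor:absolute}.

It suffices to show that every closed $Y\subseteq\Spc(\cC)$ is constructible, since then every open subset is quasi-compact. Suppose that $Y$ is not. Choose a minimal closed $Z\subseteq\Spc(\cB)$ for which $Y\cap\phi^{-1}(Z)$ is not constructible. Then $Z$ is irreducible, say $Z=\cl P$.

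The set $Y$ is a filtered intersection of supports, and $\phi^{-1}(P)$ is noetherian. So some support $W\supseteq Y$ agrees with $Y$ on $\phi^{-1}(P)$. Take $V\subseteq Z$ as in Corollary~\ref{cor:dense}. As $Y$ is closed, we obtain
\[
Y\cap\phi^{-1}(V)=W\cap\phi^{-1}(V).
\]
This set is constructible, because $V$ is locally closed in a noetherian space. The set $Y\cap\phi^{-1}(Z\smallsetminus V)$ is constructible by minimality. Their union is $Y\cap\phi^{-1}(Z)$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:field}
Let $\cB\to\cC$ be a finitely presented map of Schur-finite 2-rings, with $\cB$ stratified and $\Spc(\cB)$ noetherian. Then the localizing $\otimes$-ideals of $\Ind(\cC)$ correspond to the subsets of the noetherian space $\Spc(\cC)$, and the thick $\otimes$-ideals of $\cC$ to its specialization closed subsets. Every smashing ideal of $\Ind(\cC)$ is compactly generated.

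This applies when $\cB=\Perf(S)$ for a noetherian $\Q$-algebra $S$, in particular for a field of characteristic zero.
\end{corollary}
\begin{proof}
Combine Theorems~\ref{thm:strat} and~\ref{thm:hilbert} with Balmer's classification \cite[Theorem~4.10]{Bal05}. A stratified category with noetherian spectrum satisfies the telescope conjecture \cite[Theorem~9.11]{BHS}. The hypotheses hold for $\Perf(S)$ by \cite{Nee} and Fact~\ref{fact:hys}(b).
\end{proof}

We end by comparing some special cases with the literature.

\begin{example}\label{exa:space}
Corollary~\ref{cor:field} applies to every compact rational $\E_\infty$-ring. Through its Sullivan model, this includes $C^*(Y;\Q)$ for every simply connected space $Y$ with $\pi_*(Y)\otimes\Q$ finite-dimensional. Shamir \cite{Sha} treated those with noetherian cohomology. That hypothesis already fails for the model with generators $x,z,y$ in cohomological degrees $2,3,4$ and $dy=xz$. Its cohomology is $\Q[x]\oplus z\,\Q[y]$, and the classes $zy^n$ generate an ideal which is not finitely generated.
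\end{example}

If $R$ is a rational $\E_\infty$-ring with $\pi_*R$ noetherian, then $\Spc(\Perf(R))$ is noetherian by \cite[Theorem~1.4]{Mat17}. Theorem~\ref{thm:hilbert} extends this conclusion to every compact $R$-algebra, whatever its homotopy ring.

Finally, let $G$ be a compact Lie group. Rational $G$-spectra are stratified \cite{Gre,BHS}, and the compact ones are Schur-finite. Indeed, after embedding an orbit $G/H$ in a representation, the fixed sets $(G/H)^K$ become linear sections of one real algebraic set. Their Betti numbers are therefore bounded, so a single Schur functor kills all geometric fixed points of $G/H_+$. By Theorem~\ref{thm:strat}, the modules over any compact commutative algebra in rational $G$-spectra form a stratified category.

\appendix
\section{Beyond Moderate Growth}

Here we show that Schur-finiteness is necessary for the basis theorem. Together with Theorem~\ref{thm:hilbert} and Lemma~\ref{lem:fp}, this proves Theorem~\ref{thm:A}.

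\begin{proposition}\label{prop:converse}
Let $X$ be an object of a 2-ring $\cC$ which is killed by no Schur functor, and let $A=\Sym(X\otimes X^\vee)$. Then $\Spc(\cC_A)$ is not noetherian.
\end{proposition}
\begin{proof}
We first construct a map $\cC\to\cC'$ after which $X\simeq\one\oplus X'$, with $X'$ not Schur-finite. If the diagram of $\mu$ contains that of $\lambda$, then $\cS_\mu(X)$ is a summand of a tensor multiple of $\cS_\lambda(X)$. So the nonempty closed sets $\supp(\cS_\lambda(X))$ form a filtered family, and they have a common point. After localizing at that point, $X$ is still not Schur-finite, and tensor products of nonzero objects are nonzero.

For $K\ne0$, the map $K\to K\otimes\Sym^k(X)\otimes\Sym^k(X)^\vee$ is adjoint to the identity of $K\otimes\Sym^k(X)$, so it is nonzero. The description \eqref{eq:D0} holds in any 2-ring, and compactness gives $K\otimes D(X)\ne0$. Taking $K=\cS_\lambda(X)$ shows that $X\simeq\one\oplus X'$ is not Schur-finite in $\cC'=\cC_{D(X)}$. By Fact~\ref{fact:hys}(b), neither is $X'$.

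Repeating this gives, for each $n$, a nonzero 2-ring $\cC_n$ under $\cC$ in which $X$ has $\one^{\oplus n}$ as a summand. Over $A$ there is a universal endomorphism $\theta$ of $X$. Let $Y_n\subseteq\Spc(\cC_A)$ be the intersection of the supports of $\cofib(\tr\theta^j)$ for $1\le j\le n$. Define $\cC_A\to\cC_n$ by letting $\theta$ permute the $n$ unit summands cyclically and kill a complement. Then $\tr\theta^j\mapsto0$ for $1\le j<n$, and $\tr\theta^n\mapsto n$. So every prime of $\cC_n$ maps into $Y_{n-1}\smallsetminus Y_n$, and $Y_1\supsetneq Y_2\supsetneq\cdots$ is an infinite descending chain of closed sets.
\end{proof}

\begin{remark}
Schur-finiteness cannot be dropped from Theorem~\ref{thm:strat} either. The free 2-ring on a pointed object is finitely presented over $\Q$ and violates the nerves of steel condition \cite[Theorem~A]{BHR}. So it is not stratified in the sense of \cite{BHS}, by \cite[Theorem~E]{BHSZ}.

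The basis theorem also needs rationality. The free $\E_\infty$-algebra over $\mathbb F_2$ on a class of degree $0$ has homotopy ring $\bigoplus_nH_*(B\Sigma_n;\mathbb F_2)$, which is polynomial on infinitely many generators. The supports of the successive Koszul objects on these generators form an infinite descending chain.
\end{remark}

\end{document}
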